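\documentclass[a4paper,12pt]{amsart}
\usepackage{times,a4wide,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Pp}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\newcommand{\YY}{\mathcal Y}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{nonumbering}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Conventions}

\begin{document}
\title{Algebraic cycles and families of surfaces of geometric genus one}
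\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Voisin's conjecture on $0$--cycles for regular surfaces of general type with $p_g=1$ that move in a family with quotient singularities whose fibre square is connected by complete rational curves. No map to a $K3$ surface is assumed: the proof constructs a correspondence with an elliptic $K3$ surface. This criterion and a companion result for coverings settle the conjecture for all Todorov surfaces, and for all minimal surfaces with $p_g=1$, $q=0$ and $K^2=|\mathrm{Tors}|\le 3$.
\end{abstract}

\maketitle

\section{Intro}

On a surface with only one holomorphic $2$--form, the Bloch--Beilinson conjectures predict that the exterior product of $0$--cycles is symmetric.

\begin{conjecture}[Voisin \cite{V96}]\label{conj}
Let $S$ be a smooth complex projective surface with $p_g(S)=1$ and $q(S)=0$. For any two $0$--cycles $a,a'$ of degree $0$, the cycles $a\times a'$ and $a'\times a$ are rationally equivalent on $S\times S$.
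\end{conjecture}

Voisin proved this for certain $K3$ surfaces, among them the double planes branched along two cubics \cite{V96}; see \cite{L16}, \cite{LG}, \cite{BL} for further examples. Among the $11$ families of Todorov surfaces, the types $(0,9)$ and $(1,10)$ were treated by Laterveer \cite{L16}, \cite{L18}, and the type $(2,12)$ by Zangani \cite{Za}. These three proofs use a double covering of a $K3$ surface, together with explicit equations for the family. Two problems are posed at the end of \cite{L18}. One is to treat the other Todorov surfaces, for which such equations are lacking. The other is to treat all surfaces with $p_g=1$, $K^2=2$ and $\pi_1=\ZZ/2\ZZ$, for which the double covering is lacking.

Our main result is a general criterion that needs neither.

\begin{nonumbering}[=Theorem \ref{main}]
Let $\Ss\to B$ be a $\QQ$--Gorenstein family of projective surfaces with at most quotient singularities, over a smooth quasi--projective base. Assume that the general fibre is a smooth minimal surface of general type with $p_g=1$ and $q=0$, and that two general points of $\Ss\times_B\Ss$ lie on a complete rational curve. Then Conjecture \ref{conj} holds for the resolution of every fibre.
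\end{nonumbering}

There is a companion result for families of coverings, of any degree, of a fixed surface (Theorem \ref{cover}). Between them, the two theorems solve both problems.

\begin{nonumbering}[=Corollary \ref{true}]
Conjecture \ref{conj} holds for
\begin{enumerate}
\item[(i)] every Todorov surface;
\item[(ii)] every minimal surface of general type with $p_g=1$, $q=0$ and $K^2=|\mathrm{Tors}|\le 3$.
\end{enumerate}
\end{nonumbering}

The surfaces in (ii) form three families, of dimensions $18$, $16$ and $14$. The first consists of all surfaces with $p_g=K^2=1$. The motivic result of \cite{L18} extends as well.

\begin{nonumbering}[=Theorem \ref{main2}]
For each surface $S$ in {\rm (i)} or {\rm (ii)}, there is a $K3$ surface $P$ such that the transcendental Chow motives $t_2(S)$ and $t_2(P)$ are isomorphic.
\end{nonumbering}

The idea of exploiting a rationally connected fibre square is Voisin's \cite{V14}, who used it to prove cases of Bloch's conjecture. Her theorem controls correspondences that are already given, so our task is to produce one. Morrison \cite{M87} attached $K3$ surfaces to surfaces with $p_g=1$ on the level of Hodge structures. We make such a construction in families, and show that the fibre product stays rationally connected when a factor is replaced by its $K3$ partner. This makes the Hodge isometry algebraic. The partner is elliptic, and for elliptic $K3$ surfaces we derive the conjecture from a Fano fourfold swept out by Inose's surfaces \cite{In}.

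We do not prove Conjecture \ref{conj} in full; Section \ref{spec} indicates what is missing. The analogue for $p_g=0$ is Bloch's conjecture, of which a proof has been announced in \cite{OAI}. Nothing below depends on that preprint, or on the algebraicity of the Kuga--Satake correspondence.

\begin{convention}
We work over $\C$. Chow groups $A^\ast$ and cohomology groups have rational coefficients unless stated otherwise. By Rojtman's theorem \cite{Ro}, it suffices to prove Conjecture \ref{conj} with these coefficients. For a surface, $A^2_{hom}$ is the group of $0$--cycles of degree $0$, and $\mathrm{Tors}$ is the torsion subgroup of the Picard group. A {\em Weierstrass $K3$ surface\/} is the Weierstrass model of an elliptic $K3$ surface with a section; it has at most rational double points. The {\em transcendental part\/} of a smooth family of surfaces is the smallest rational subvariation of $H^2$ containing $H^{2,0}$.
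\end{convention}

\section{Surfaces of geometric genus one}

Here we collect some facts on $0$--cycles, and describe the surfaces to which the main results will be applied.

\subsection{Families}

\begin{definition}\label{adm}
A flat projective family of surfaces $\Ss\to B$, with $B$ smooth, irreducible and quasi--projective, is {\em admissible\/} if:
\begin{enumerate}
\item[(a)] the general fibre is a smooth minimal surface of general type with $p_g=1$, $q=0$;
\item[(b)] all fibres have at most quotient singularities, and the family is $\QQ$--Gorenstein (near each singular point, it comes from an equivariant deformation of the index one cover);
\item[(c)] two general points of $\Ss\times_B\Ss$ lie in the image of a morphism $\PP^1\to\Ss\times_B\Ss$.
\end{enumerate}
\end{definition}

Quotient singularities are rational, so the resolution of every fibre has $p_g=1$ and $q=0$. On a smooth variety, a general rational curve through two general points is very free, and its general deformation avoids any given subset of codimension $2$ \cite[II.3]{Ko}.

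\begin{theorem}[{Voisin \cite[Theorem 0.6]{V14}}]\label{vois}
Let $\Ss\to B$ be a smooth projective family of regular surfaces, such that a smooth compactification of $\Ss\times_B\Ss$ is rationally connected. If $\Gamma\in A^2(\Ss\times_B\Ss)$ acts as zero on $H^{2,0}$ of the fibres, then each $\Gamma_b$ acts nilpotently on $A^2_{hom}(S_b)$.
\end{theorem}

\begin{lemma}\label{basic}
{\rm (i)} If Conjecture \ref{conj} holds for $P$, and a correspondence maps $A^2_{hom}(P)$ onto $A^2_{hom}(S)$, then it holds for $S$.

{\rm (ii)} Let $\Ss\to B$ be a flat projective family of surfaces with quotient singularities, over a smooth irreducible base. If Conjecture \ref{conj} holds for the resolution of the very general fibre, it holds for the resolution of every fibre. The same goes for the property that a given involution of $\Ss$ over $B$ acts trivially on $A_0$.
\end{lemma}

\begin{proof}
For (i), apply the square of the correspondence.

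For (ii), the fibres of a resolution $\wt S_b\to S_b$, and of its square, are chain connected by rational curves. Hence these maps are isomorphisms on $A_0$: an inverse sends a point to any of its preimages. We may therefore work on the singular fibres. The conjecture says that
\[ (x_1-x_2)\times(x_3-x_4)=(x_3-x_4)\times(x_1-x_2) \]
for all points $(x_1,\dots,x_4)$ of the fourth fibre power of $\Ss$, which is irreducible. Join a given point to a very general point by a curve, and specialize \cite[20.3]{Fu}. The case of an involution is the same.
\end{proof}

\subsection{Todorov surfaces}

\begin{definition}[\cite{M88}]
A {\em Todorov surface\/} is a surface $S$ of general type with $p_g=1$ and $q=0$, with an involution $\iota$ such that the bicanonical map is $\iota$--invariant and $S/\iota$ is birational to a $K3$ surface $P$. We call $P$ the {\em associated\/} $K3$ surface, and we take $S$ minimal.
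\end{definition}

The surface $P$ contains $K_S^2+8$ disjoint $(-2)$--curves \cite[Theorem 5.2]{M88}. Its Picard number is thus at least $5$, so it has a genus one fibration \cite[Chapter 11]{Hu}. The following fact is also part of the theory in \cite{M88}; we include a proof.

\begin{lemma}\label{moves}
Let $\bar S$ be the canonical model of a Todorov surface, let $\pi\colon\bar S\to Y=\bar S/\iota$, and write $\pi_\ast\OO_{\bar S}=\OO_Y\oplus\LL$. The space $V=\mathrm{Hom}(\LL\otimes\LL,\OO_Y)$ has dimension $K_S^2+2$.
\end{lemma}

\begin{proof}
The involution acts on $H^0(2K_S)$ as a scalar. It fixes the square of the $2$--form, so it acts trivially.

Blow up the isolated fixed points of $\iota$, and let $\Sigma$ be the smooth quotient. Its branch divisor is $C+\sum N_i\sim 2L$, where the $(-2)$--curves $N_i$ come from the isolated fixed points. Write $K=K_\Sigma$. The anti--invariant bicanonical forms make up $H^0(2K+L)$, so this space is zero. Also $h^2(2K+L)=h^0(-K-L)=0$, because $K+L$ is big. Finally $\chi(K+L)=\chi(\OO_S)-\chi(\OO_\Sigma)=0$. Riemann--Roch now gives
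\[ K\cdot(2K+C)=2K\cdot(K+L)=2\chi(2K+L)\le 0 .\]
The divisor $2K+C$ pulls back to $2K_S$, so it is nef, and it has degree zero exactly on the curves contracted by $\Sigma\to Y$. The effective divisor $K$ is therefore contracted, and $K_Y\sim0$. It follows that $V=H^0(2K_{\bar S})^\iota=H^0(2K_S)$, which has dimension $K_S^2+2$.
\end{proof}

\subsection{Surfaces with $K^2=|\mathrm{Tors}|\le3$}

For $m=1,2,3$, put $(d_0,d_1,d_2)=(6,3,2)$, $(4,4,2)$, $(3,3,3)$ respectively. The group
\[ H=\bigl\{(\lambda_0,\lambda_1,\lambda_2)\in(\C^\ast)^3\ \big\vert\ \lambda_0^{d_0}=\lambda_1^{d_1}=\lambda_2^{d_2}=\lambda_0\lambda_1\lambda_2\bigr\} \]
acts on $\A^5$ by scaling the three blocks of coordinates $x$, $(y_1,y_2)$, $(z_1,z_2)$. The quotient $Q=(\A^5\setminus 0)/H$ is, in the three cases,
\[ \PP(1,2,2,3,3),\qquad \PP(1,1,1,2,2)/\mu_2,\qquad \PP^4/\mu_3 ,\]
where $\zeta\in\mu_m$ acts as $(x,y,z)\mapsto(x,\zeta y,\zeta^{-1}z)$. Let $U$ be the space of $\mu_m$--invariant forms of weighted degree $d_0$. It contains $x^{d_0}$, the monomials $xy_iz_j$, all forms of degree $d_1$ in $y$, and all forms of degree $d_2$ in $z$.

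\begin{theorem}[Catanese \cite{Ca}, Catanese--Debarre \cite{CD}, Murakami \cite{Mu}]\label{class}
Let $S$ be a minimal surface of general type with $p_g=1$, $q=0$ and $K_S^2=|\mathrm{Tors}|=m\le3$. Its canonical model is a complete intersection $\{F=F'=0\}$ with $F,F'\in U$, contained in the smooth locus of $Q$.
\end{theorem}

\begin{proposition}\label{family}
For each $m$, these canonical models are fibres of an admissible family.
\end{proposition}

\begin{proof}
The group $H$ acts freely wherever two blocks of coordinates are non--zero. So $\mathrm{Sing}(Q)$ consists of the point $y=z=0$ and the lines $x=z=0$ and $x=y=0$. The system $U$ defines a finite morphism $Q\to\PP^N$, and this is an immersion on $Q_{\rm reg}$. Indeed, where $xy_1\ne0$ one has the local coordinates
\[ y_2/y_1,\quad y_1^{d_1}/x^{d_0},\quad xy_1z_1/x^{d_0},\quad xy_1z_2/x^{d_0},\]
and where $y_1z_1\neq0$ one has
\[ y_2/y_1,\quad z_2/z_1,\quad z_1^{d_2}/y_1^{d_1},\quad xy_1z_1/y_1^{d_1}.\]
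All of these are ratios of elements of $U$. The other charts are analogous.

Let $B\subset\bar B=\PP(U)^2$ be the open set where $\{F=F'=0\}$ is a surface that meets $\mathrm{Sing}(Q)$ in a finite set and has at most rational double points in the orbifold charts of $Q$. The family over $B$ satisfies (a) and (b), and contains the canonical models. We claim that $B$ contains the general point of every prime divisor $D\subset\bar B$.

Suppose first that the general member of $D$ misses $\mathrm{Sing}(Q)$. The divisor $D$ dominates a factor of $\bar B$, say the first. For general $F$, the threefold $\{F=0\}\cap Q_{\rm reg}$ is smooth and immersed in $\PP^N$. As in the construction of Lefschetz pencils, its hyperplane sections have at most nodes, apart from a set of hyperplanes of codimension $2$. This proves the claim for $D$.

Otherwise, the general member of $D$ is a general surface through a general point $p$ of one of the two lines, say $x=z=0$. The elements of $U$ vanishing at $p$ have no other common zero. By Bertini, the surface is smooth and disjoint from $\mathrm{Sing}(Q)$ away from $p$. In the orbifold chart at $p$, elements of $U$ have no terms linear in $x,z_1,z_2$. So $F=0$ is a smooth threefold with these three coordinates. After subtracting a multiple of $F$ from $F'$, the quadratic part of $F'$ on this threefold has general coefficients for $xz_1$ and $xz_2$. It therefore has rank at least $2$, and the isolated singularity is of type $A$. This proves the claim.

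For (c), let $Q_2\subset Q_{\rm reg}^2$ be the set of pairs with distinct images in $\PP^N$. Its complement in $Q^2$ has codimension at least $2$, and $Q$ is a finite quotient of $\PP^4$. Hence two general points of $Q_2$ lie on a complete rational curve in $Q_2$. The same then holds for the incidence variety $I\subset Q_2\times\bar B$, which is a fibre product of two projective bundles over $Q_2$.

The fibres of $I\to\bar B$ have dimension at most $4$, unless $F'$ vanishes on a component of $\{F=0\}$. Such a component spans at least a $\PP^3$, so this happens in codimension at least $4$, and there the fibres have dimension $6$. By the claim, the preimage of $\bar B\setminus B$ has codimension at least $2$ in $I$. General very free curves avoid it, and so lie in $\Ss\times_B\Ss$.
\end{proof}

\section{Main result}

In this section we deduce the main theorem from two propositions, whose proofs occupy Sections \ref{seckey} and \ref{secell}. We then treat coverings.

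\begin{theorem}\label{main}
Let $\Ss\to B$ be an admissible family. For general $b\in B$, there exist an elliptic $K3$ surface $P_b$ and a correspondence inducing an isomorphism
\[ A^2_{hom}(S_b)\ \cong\ A^2_{hom}(P_b).\]
Conjecture \ref{conj} holds for the resolution of every fibre of $\Ss\to B$.
\end{theorem}

\begin{proposition}\label{key}
Let $\Ss\to B$ be admissible. There is a flat projective family $\Pp\to B$ of Weierstrass $K3$ surfaces with the following properties. Over a suitable dense open $B^\circ\subset B$, let $\Ss^\circ$ be the restriction of $\Ss$, and $\Pp^\circ$ the family of minimal resolutions of the fibres of $\Pp$. Then:
\begin{enumerate}
\item[(i)] $\Ss^\circ$ and $\Pp^\circ$ are smooth over $B^\circ$, and their transcendental parts are Hodge isometric;
\item[(ii)] smooth compactifications of $\Ss^\circ\times_{B^\circ}\Pp^\circ$ and of $\Pp^\circ\times_{B^\circ}\Pp^\circ$ are rationally connected.
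\end{enumerate}
\end{proposition}

\begin{proposition}\label{ell}
Conjecture \ref{conj} holds for $K3$ surfaces with a genus one fibration.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\bar Z$ be a smooth projective compactification of $\Ss^\circ\times_{B^\circ}\Pp^\circ$. The isometry of Proposition \ref{key} is a monodromy invariant Hodge class in $H^4(S_b\times P_b)$. By the global invariant cycle theorem and the semisimplicity of polarized Hodge structures, it is the restriction of a Hodge class in $H^4(\bar Z)$. Hodge classes of degree $4$ are algebraic on any smooth projective variety whose $A_0$ is supported in dimension at most $3$ \cite[Theorem 1]{BS}. This applies to the rationally connected variety $\bar Z$. We obtain
\[ \Gamma\in A^2(\Ss^\circ\times_{B^\circ}\Pp^\circ) \]
inducing the isometry on each fibre.

The relative correspondences ${}^t\Gamma\circ\Gamma-\Delta$ and $\Gamma\circ{}^t\Gamma-\Delta$ act as zero on $H^{2,0}$. Theorem \ref{vois} applies to the first by Definition \ref{adm}(c), and to the second by Proposition \ref{key}(ii). So both act nilpotently on $A^2_{hom}$, and $\Gamma_b$ is an isomorphism on $A^2_{hom}$ for $b\in B^\circ$. The last assertion follows from Proposition \ref{ell} and Lemma \ref{basic}.
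\end{proof}

The result for coverings is a relative form of Theorem \ref{vois}, and its proof follows the method of \cite{V14}. There is no restriction on the degree or on $p_g$.

\begin{theorem}\label{cover}
Let $\Ss\to B$ be a smooth projective family of regular surfaces over a smooth irreducible base. Let $f\colon\Ss\to P$ be a morphism to a smooth projective surface, surjective on each fibre, with $p_g(S_b)=p_g(P)$. Assume that the general fibre of $\Ss\times_B\Ss\to P\times P$ is birational to a rationally connected variety. Then
\[ (f_b)_\ast\colon A^2_{hom}(S_b)\to A^2_{hom}(P) \]
is an isomorphism for all $b$.
\end{theorem}

\begin{proof}
Let $d=\deg f_b$ and $\Pi=\Delta-\frac1d(f\times f)^\ast\Delta_P$. Each $\Pi_b=1-\frac1d f_b^\ast f_{b\ast}$ is a projector, and we must show that it kills $A^2_{hom}(S_b)$. By specialization, we are free to shrink $B$. Choose smooth projective compactifications $X$ of $\Ss\times_B\Ss$ and $\bar\Ss$ of $\Ss$, with simple normal crossing boundaries and with morphisms $p_1,p_2\colon X\to\bar\Ss$ and $g\colon X\to P\times P$.

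Fix a fibre $j\colon S_0\times S_0\to X$, and put $h=g\circ j$. The general fibre of $g$ is rationally connected, so $d^2x=j_\ast h^\ast g_\ast x$ for general $x\in X$. In particular, $A_0(\bar\Ss)$ is supported on $S_0$. By \cite{BS}, Hodge classes in $H^4(\bar\Ss)$ are algebraic, and the correspondence $\Delta_X-d^{-2}j_\ast h^\ast g_\ast$ is supported on $D\times X$ for a divisor $D$. Pull back a cycle $\xi\in A^2_{hom}(X)$ by this correspondence. The result comes from a homologically trivial divisor on a resolution of $D$. Thus
\begin{equation}\label{griff}
\text{every }\xi\in A^2_{hom}(X)\text{ is algebraically equivalent to a cycle in }g^\ast A^2(P\times P).
\end{equation}

The projector $\Pi_b$ is symmetric, and it kills $H^0$, $H^4$ and $H^{2,0}$. Its class is therefore a combination of exterior products of divisors. Spread these divisors out over a generically finite cover of $B$, and push forward. After shrinking $B$, we get a relative cycle $\gamma$ such that each $\gamma_b$ is a combination of exterior products, and $\Theta=\Pi-\gamma$ is fibrewise homologically trivial.

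The fibres have no odd cohomology, so the Leray spectral sequence shows that $[\Theta]$ lies in $p_1^\ast H^4(\Ss)+p_2^\ast H^4(\Ss)$. Let $\bar\Theta$ extend $\Theta$ to $X$. Strictness of the weight filtration and semisimplicity give
\[ [\bar\Theta]=p_1^\ast\alpha_1+p_2^\ast\alpha_2+\beta ,\]
where $\alpha_1,\alpha_2\in H^4(\bar\Ss)$ are Hodge classes, and $\beta$ is pushed forward from Hodge classes of degree $2$ on the boundary components. All these classes are algebraic. Subtract cycles representing them, apply (\ref{griff}), and restrict to a fibre. We find that
\[ \Pi_b-\delta-(f_b\times f_b)^\ast\xi' \]
is algebraically trivial, for some $\xi'\in A^2(P\times P)$ and some combination $\delta$ of exterior products.

Since $\Pi_b\circ f_b^\ast=0$, the correspondence $\Pi_b-\Pi_b\circ\delta$ is algebraically trivial as well. It is therefore nilpotent \cite{Voe}, \cite{V96}. As $\delta$ kills $A^2_{hom}(S_b)$, the projector $\Pi_b$ acts nilpotently on this group, hence as zero.
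\end{proof}

\begin{corollary}\label{true}
Conjecture \ref{conj} holds for
\begin{enumerate}
\item[(i)] every Todorov surface;
\item[(ii)] every minimal surface of general type with $p_g=1$, $q=0$ and $K^2=|\mathrm{Tors}|\le3$.
\end{enumerate}
In case {\rm (i)}, the involution $\iota$ acts trivially on $A_0(S)$.
\end{corollary}

\begin{proof}
Case (ii) follows from Proposition \ref{family} and Theorem \ref{main}.

For (i), use the notation of Lemma \ref{moves}. Each $s\in V$ defines an algebra structure on $\OO_Y\oplus\LL$. This gives a flat family of double covers $\bar S_s\to Y$, containing $\bar S$, in which $H^\ast(\OO)$ is constant. Restrict to the open set of $V$ where the fibres have at most rational double points. Resolving the generic fibre, we obtain over a smaller open set a smooth family of surfaces with $p_g=1$ and $q=0$, mapping to the associated $K3$ surface $P$.

As $\dim V\ge2$, two general points $y,y'\in Y$ impose independent conditions on $V$. The fibre of the fibre square over $(y,y')$ is birational to
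\[ \{(s,z,z')\in V\times\A^2\ \vert\ s(y)=z^2,\ s(y')=z'^2\},\]
which is an affine space. By Theorem \ref{cover}, the covering involution acts trivially on $A_0(\bar S_s)$ for general $s$. By Lemma \ref{basic}(ii), $\iota$ acts trivially on $A_0(S)$. Hence $A^2_{hom}(S)\cong A^2_{hom}(P)$, and Proposition \ref{ell} applies to $P$.
\end{proof}

\begin{corollary}
For $S$ as in Theorem \ref{main} or Corollary \ref{true}, the Hodge structure $\wedge^2H^2(S)\subset H^4(S\times S)$ is supported on a divisor, as the generalized Hodge conjecture predicts.
\end{corollary}

\begin{proof}
The antisymmetrizing projector on $h^2(S)\otimes h^2(S)$ kills $0$--cycles, so the decomposition argument of \cite{BS} applies, as observed in \cite{V96}.
\end{proof}

\section{$K3$ partners}\label{seckey}

This section proves Proposition \ref{key}. We first construct $\Pp$ over all of $B$, including the points where $S_b$ is singular. This is what allows us to transfer rational connectedness afterwards.

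\subsection{The family}

Let $\Lambda$ be the even unimodular lattice of signature $(2,18)$, and let
\[ \DD=\{x\in\PP(\Lambda_\C)\ \vert\ x^2=0,\ x\cdot\bar x>0\}.\]
A {\em root\/} is a vector of square $-2$. For $x\in\DD$, let $R_x$ be the finite group generated by the reflections in the roots of $\Lambda$ orthogonal to $x$. A marking of an elliptic $K3$ surface with a section identifies $\Lambda$ with the orthogonal complement of the fibre and the section.

We use the Torelli theorem and the surjectivity of the period map in the following form (see \cite{BR}, \cite[Chapters 6, 7]{Hu}, \cite{AE}). Marked elliptic $K3$ surfaces have a fine, non--Hausdorff moduli space. It maps onto $\DD$ by a local isomorphism, and $R_x$ permutes the points over $x$ simply transitively. The universal families on the different sheets differ by flops in $(-2)$--curves of the fibres disjoint from the section. Their Weierstrass models therefore glue to an $O(\Lambda)$--equivariant flat family $\KK\to\DD$, and
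\begin{equation}\label{triv}
R_x\ \text{acts trivially on the fibre}\ \KK_x .
\end{equation}
Let $\Gamma_3\subset O(\Lambda)$ be the kernel of reduction modulo $3$, which is torsion free. The family $\KK/\Gamma_3\to\DD/\Gamma_3$ is algebraic, since its base is finite over the moduli stack of Weierstrass $K3$ surfaces.

Now let $S$ be a smooth fibre of $\Ss\to B$, and let $m=K_S^2\geq1$. The lattice $H_S=H^2(S,\ZZ)/\text{torsion}$ is unimodular of signature $(3,19-m)$. Add orthogonal vectors $e_1,\dots,e_m$ of square $-1$. The vector
\[ k=K_S+e_1+\dots+e_m \]
is primitive, isotropic and characteristic. So $k^\perp/\ZZ k$ is even and unimodular of signature $(2,18)$, that is, isomorphic to $\Lambda$. It contains $K_S^\perp\subset H_S$. Declaring the $e_i$ constant and of type $(1,1)$, we obtain a variation of Hodge structure with lattice $\Lambda$ over the open set $B_{\rm sm}$ of smooth fibres.

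\begin{lemma}\label{mono}
For every $b\in B$, the local monodromy group $G_b\subset O(\Lambda)$ at $b$ is finite. If $G_b$ fixes a point $x\in\DD$, then $G_b\subset R_x$.
\end{lemma}

\begin{proof}
Each singularity of $S_b$ has a $\QQ$--Gorenstein smoothing. By \cite[Section 3]{KSB}, it is a rational double point or of type $\frac1{dn^2}(1,dna-1)$. In the second case, the versal $\QQ$--Gorenstein deformation is
\[ \{uv=w^{dn}+t_{d-1}w^{(d-1)n}+\dots+t_0\}/\mu_n .\]
The general singular member of this deformation has either a node, whose monodromy is the reflection in a root, or a point $\frac1{n^2}(1,na-1)$, whose Milnor fibre is a rational homology ball. So in both cases the monodromy group of the versal deformation is generated by reflections in roots of the Milnor lattice, which is negative definite.

The links are rational homology spheres, and the local monodromy is trivial on the orthogonal complement of the Milnor lattices. Thus $G_b$ acts on $H_S$ through the Weyl group of a negative definite root lattice. In a Weyl group, the pointwise stabilizer of a subspace is generated by the reflections it contains. Hence each element of $G_b$ is a product of reflections in roots orthogonal to all $G_b$--invariant vectors. These roots lie in $K_S^\perp\subset\Lambda$.

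The orthogonal complement of $\Lambda^{G_b}$ is negative definite. A common eigenvector $x$ with $x\cdot\bar x>0$ must therefore be invariant. So it is orthogonal to these roots.
\end{proof}

Let $G$ be the image of the monodromy in $O(\Lambda)/\Gamma_3$, and let $B'\to B$ be the normalization of $B$ in the corresponding $G$--cover of $B_{\rm sm}$. Near a point $b'\in B'$ over $b$, the monodromy lies in $G_b\cap\Gamma_3=1$. So the period map lifts locally to a component of $\DD$, which is a bounded convex domain. By Riemann's extension theorem and the maximum principle, it extends over $b'$ with values in $\DD$. We get a $G$--equivariant map $B'\to\DD/\Gamma_3$, which is algebraic by Borel's theorem \cite{Bo}.

Let $\Pp'\to B'$ be the pull--back of $\KK/\Gamma_3$. The stabilizer of $b'$ in $G$ is $G_b$. By Lemma \ref{mono} and (\ref{triv}), it acts trivially on the fibre of $\Pp'$ over $b'$. Take a sufficiently divisible power of a $G$--linearized relatively ample line bundle. The graded pieces of its relative section algebra are vector bundles on $B'$, and the stabilizers act trivially on their fibres. By Kempf's descent lemma, they descend to $B$. Hence $\Pp'$ descends to a flat projective family $\Pp\to B$ of Weierstrass $K3$ surfaces.

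A marking restricted to $\Lambda^{R_x}$ does not depend on the choice of sheet, and $\Lambda^{R_x}$ contains the transcendental lattice. So the markings identify the transcendental parts of the two families. This proves Proposition \ref{key}(i). We write $\TT$ for the common transcendental part.

\subsection{Rational connectedness}

\begin{lemma}\label{saito}
Let $f\colon X\to T$ and $g\colon Z\to T$ be surjective projective morphisms of smooth irreducible varieties, of the same relative dimension. Assume that for each $j$, over a dense open subset, the variations $R^jf_\ast\QQ$ and $R^jg_\ast\QQ$ are isomorphic up to direct summands without $(j,0)$--part. Then $f_\ast\Omega^r_X\cong g_\ast\Omega^r_Z$ for all $r$.
\end{lemma}

\begin{proof}
We use Saito's decomposition theorem, and the compatibility of the graded de Rham complex with direct images \cite[5.3.1, 2.3.7]{Sa}. They express $Rf_\ast\Omega^r_X$ as a direct sum of shifts of complexes $\mathrm{gr}^F_{-r}\mathrm{DR}(M)$. Here $M$ runs over the summands with strict support of the direct image of the constant Hodge module.

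The sheaf $f_\ast\Omega^r_X$ is torsion free, so only summands that contribute at the generic point of $T$ contribute at all. Such a summand is the intermediate extension of a subvariation $\mathcal V\subset R^jf_\ast\QQ$, and is determined by $\mathcal V$. Generically, the term of degree $0$ in its complex is $\Omega_T^{r-j}\otimes\mathcal V^{j,0}$. So variations with $\mathcal V^{j,0}=0$ do not contribute. The same applies to $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}{\rm (ii)}]
We treat the two cases together. In the first, $T$ is a resolution of $\Ss$ and $\YY=T\times_B\Pp$. In the second, $T=B$ and $\YY=\Pp\times_B\Pp$. In both, $\YY\to T$ is flat and projective, and its fibres are integral with rational Gorenstein singularities. Hence $\YY$ has canonical singularities \cite{El}.

Choose a projective resolution $Z\to\YY$ that is an isomorphism over $\YY_{\rm reg}$, such that the general fibre $F$ of $g\colon Z\to T$ is a smooth $K3$ surface, respectively the square of one. Choose a projective resolution $X$ of $\Ss\times_B\Ss$ with a morphism $f\colon X\to T$. By Definition \ref{adm}(c), $X$ contains a complete very free rational curve. Lemma \ref{saito} applies to $f$ and $g$: on both sides the relevant variations are $\QQ,\TT$ in the first case, and $\QQ,\TT^{\oplus2},\TT^{\otimes2}$ in the second.

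Suppose that a smooth projective compactification $\bar Z$ of $Z$ is not rationally connected. The base of its maximal rationally connected fibration has dimension $r\ge1$. It is not uniruled \cite{GHS}, so its canonical bundle is pseudo--effective \cite{BDPP}. This yields a pseudo--effective line bundle $L$ on $\bar Z$ with a non--zero map $L\to\Omega^r_{\bar Z}$.

For very general $F$, the restriction $L\vert_F$ is pseudo--effective. The bundle $\Omega^r_Z\vert_F$ is an iterated extension of the bundles $\Omega^j_F$, which are semistable of slope $0$. So $L\vert_F$ is numerically trivial, and hence trivial. Thus $L\vert_Z$ is represented by a vertical divisor. Because $\YY\to T$ is flat with integral fibres, there is a line bundle $M$ on $T$ with
\[ L\cong g^\ast M\quad\text{over }\YY_{\rm reg}.\]
Let $u\colon\PP^1\to X$ be a very general member of a family of very free curves. We estimate $\deg u^\ast f^\ast M$ in two ways.

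Holomorphic forms on $\YY_{\rm reg}$ extend to $Z$, locally over $\YY$ \cite[Theorem 1.4]{GKKP}. So we have a non--zero map
\[ M\ \to\ g_\ast\Omega^r_Z\cong f_\ast\Omega^r_X ,\]
and hence a non--zero map $f^\ast M\to\Omega^r_X$. As $u^\ast T_X$ is ample, $\deg u^\ast f^\ast M<0$.

On the other hand, consider the projective variety $\YY\times_T\PP^1$. The singular points of its fibres over $\PP^1$ form a set of codimension at least $2$. A very general complete intersection curve $C$ avoids this set, and so maps to $\YY_{\rm reg}\subset Z$. Its image passes through a very general point of $Z$. Since $L$ is pseudo--effective,
\[ 0\ \le\ \deg L\vert_C=\deg(C/\PP^1)\cdot\deg u^\ast f^\ast M .\]
This is a contradiction.
\end{proof}

\section{Elliptic $K3$ surfaces}\label{secell}

This section proves Proposition \ref{ell}. A $K3$ surface with a genus one fibration has a dominant rational map to its Jacobian $K3$ surface. Points in a general fibre of this map differ by torsion on a genus one curve, so the map is an isomorphism on $A_0$ (cf.\ \cite{BKL}). By Lemma \ref{basic}, we may therefore assume that $P$ is given by
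\[ y^2=x^3+a(t)x+b(t),\]
with $a,b$ general of degrees $8$ and $12$. Write $E_t$ for the fibres, $\delta=4a^3+27b^2$, and $\sigma$ for the involution of $P\times P$ exchanging the factors.

Let $e=(e_0,e_1,e_2)$ be coordinates on $\PP^2=\mathrm{Sym}^2\PP^1$. The symmetric expressions
\[ \alpha=a(s)a(t),\qquad \beta=b(s)b(t),\qquad \nu=\delta(s)\delta(t) \]
define forms in $e$ of degrees $8$, $12$ and $24$. The curve $\nu=0$ consists of $24$ distinct tangent lines to a conic, so it has only nodes. Give $X,Y,v$ the weights $4,6,12$, and define $W\subset\PP(1,1,1,4,6,12)$ by
\[ v^2-4Gv+\nu=0,\qquad\text{where}\quad G=X^3-3\alpha X+\tfrac{27}2\beta-Y^2 .\]
The general fibre of $W\dashrightarrow\PP^2$ is birational to an elliptic $K3$ surface over the $v$--line, with fibres of type $II^\ast$ at $0$ and $\infty$. Its $2$--form is $\omega=dX\wedge dv/(vY)$. This is Inose's surface for $E_s\times E_t$ \cite{In}, \cite{KK}.

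\begin{lemma}\label{fano}
A resolution of $W$ is rationally connected.
\end{lemma}

\begin{proof}
Consider the affine cone over $W$, minus its vertex. Its singular locus is contained in
\[ \{Y=0,\ v=2G,\ v^2=\nu\}\ \cup\ \{v=G=\nu=0\},\]
which has codimension $3$ in $\A^6$. So the punctured cone is normal. At each singular point, the Hessian of the equation has rank at least $2$:
\begin{itemize}
\item if $v\ne0$, then $Y=0$, and the Hessian in $(v,Y)$ has determinant $16v$;
\item if $v=0$ and $e\neq0$, then $e$ is a node of $\nu=0$, and the Hessian in $e$ has rank $2$;
\item if $v=0$ and $e=0$, then $X^3=Y^2\ne0$, and the Hessian in $(v,Y)$ has determinant $-64Y^2$.
\end{itemize}
So the singularities are analytically of the form $u_1u_2=h(u_3,\dots,u_6)$ with $h\ne0$, and these are canonical. The $\C^\ast$--action has finite stabilizers, which are trivial outside the codimension $3$ locus $e=0$. Hence $W$ is log terminal, and $K_W=\OO_W(24-25)$ is anti--ample. Log terminal Fano varieties are rationally connected \cite{Zh}.
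\end{proof}

\begin{lemma}\label{map}
There is a dominant rational map $\psi\colon P\times P\dashrightarrow W$ over $\PP^2$.
\end{lemma}

\begin{proof}
Fibre by fibre this is Inose's construction. We need it over the field $\C(s,t)$. Write $y_i^2=x_i^3+a_ix_i+b_i$ for $E_s$ and $E_t$, put $\delta_i=4a_i^3+27b_i^2$, and set $w=y_2/y_1$. Then $(x_1,x_2)$ lies on the plane cubic
\[ w(x_1^3+a_1x_1+b_1)=w^{-1}(x_2^3+a_2x_2+b_2) \]
over $k=\C(s,t,w)$. We claim that the Jacobian of this cubic is
\begin{equation}\label{jac}
Y^2=X^3-3a_1a_2X+\tfrac{27}2b_1b_2-\tfrac14(\delta_1w^2+\delta_2w^{-2}).
\end{equation}

Adjoin $p$ with $p^3=w$. In the variables $\xi=px_1$ and $\eta=x_2/p$, the cubic is
\[ \xi^3+c_1\xi-\eta^3-c_2\eta+c_0=0,\qquad c_1=a_1p^2,\quad c_2=a_2p^{-2},\quad c_0=b_1w-b_2/w .\]
Substituting $\xi=\eta+d$ gives a quadratic equation in $\eta$, with discriminant
\[ -3d^4-6(c_1+c_2)d^2-12c_0d+(c_1-c_2)^2 .\]
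This quartic has invariants $I=144c_1c_2$ and $J=432(4c_1^3+4c_2^3+27c_0^2)$. The Jacobian $Y^2=X^3-27IX-27J$ rescales to (\ref{jac}). So the claim holds over $k(p)$. As $j\neq0,1728$, the two elliptic curves over $k$ differ by a quadratic twist. This twist is split by a cubic extension, so it is trivial.

A genus one curve dominates its Jacobian over the ground field. Putting $v=\delta_1w^2$ turns (\ref{jac}) into $4G=v+\nu/v$, which is the equation of $W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ell}]
Replace $W$ by a resolution with a morphism to $\PP^2$. Take a general pair $(s,t)$, with image $e\in\PP^2$, and put $E=E_s\times E_t$. We have two dominant rational maps
\[ \phi_1=\psi\vert_E,\quad \phi_2=(\psi\circ\sigma)\vert_E\ \colon\ E\dashrightarrow W_e .\]
Let $\theta=\frac{dx_1}{y_1}\wedge\frac{dx_2}{y_2}$. Then $\phi_1^\ast\omega=c(s,t)\theta$ for some $c\in\C(s,t)^\ast$, and $\phi_2^\ast\omega=-c(t,s)\theta$.

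These two forms are different. Otherwise $c$ would be antisymmetric, and $c^{-1}ds\wedge dt$ would descend to a rational form $\tau$ on $\PP^2$. Then $\psi^\ast(\tau\wedge\omega)=ds\wedge dt\wedge\theta$ would be the holomorphic $4$--form of $P\times P$. So $\tau\wedge\omega$ would be holomorphic on $W$, contrary to Lemma \ref{fano}.

Let $\Xi\in A^2(E\times W_e)$ be the graph of $\phi_1$ minus the graph of $\phi_2$. We have shown that $\Xi^\ast\omega\ne0$. Since $\Xi_\ast$ is adjoint to $\Xi^\ast$, the composition $\Xi^\ast\Xi_\ast$ is non--zero on $H^{2,0}(E)$. So it is an automorphism of the transcendental cohomology of $E$, which is an irreducible Hodge structure. The motive of $E$ is finite--dimensional, so by Kimura's nilpotence theorem \cite{Ki} the composition is an automorphism of $t_2(E)$. It is thus bijective on the Albanese kernel of $E$ \cite{KMP}.

Every cycle $z$ in this kernel can therefore be written as
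\[ z=\phi_1^\ast y-\phi_2^\ast y,\]
with $y\in A_0(W_e)$ of degree $0$. Move $y$ into the open set over which $\psi$ is a finite \'etale cover. The fibre of $P\times P$ over $e$ is $E\sqcup\sigma(E)$, so
\[ \psi^\ast y=\phi_1^\ast y+\sigma_\ast\phi_2^\ast y\quad\text{in }A_0(P\times P).\]
By Lemma \ref{fano}, $y=0$ in $A_0(W)$. It follows that
\[ (1-\sigma_\ast)z=(1-\sigma_\ast)\psi^\ast y=0 .\]

All points of the zero section have the same class $o\in A_0(P)$. For $x\in E_s$ and $x'\in E_t$, take $z=(x-0_s)\times(x'-0_t)$. We get
\[ (x-o)\times(x'-o)=(x'-o)\times(x-o) \]
for general $(x,x')$, and by specialization for all $(x,x')$. The cycles $x-o$ generate $A^2_{hom}(P)$.
\end{proof}

\section{Motives}

The isomorphisms of Chow groups found above lift to the transcendental motives $t_2$ of Kahn--Murre--Pedrini \cite{KMP}.

\begin{theorem}\label{main2}
Let $S$ be a Todorov surface, or the resolution of a fibre with at most rational double points in an admissible family. There is a $K3$ surface $P$ with an isomorphism of Chow motives
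\[ t_2(S)\ \cong\ t_2(P).\]
For a Todorov surface, one can take for $P$ the associated $K3$ surface. In particular, the theorem applies to all surfaces in Corollary \ref{true}.
\end{theorem}

\begin{proof}
A correspondence between regular surfaces that kills $A^2_{hom}$ is a sum of cycles that fail to dominate one of the factors \cite{BS}. It thus induces zero on $t_2$ \cite[Theorem 7.4.3]{KMP}. So it suffices to find correspondences in both directions whose two compositions act unipotently on $A^2_{hom}$.

For a Todorov surface, take the graph of $S\dashrightarrow P$ and half its transpose, and use Corollary \ref{true}. For a fibre over $B^\circ$, take $\Gamma_b$ and ${}^t\Gamma_b$ from the proof of Theorem \ref{main}.

For any other fibre with at most rational double points, take a smooth curve mapping to $B$, passing through $b$ and meeting $B^\circ$. After a finite base change, the pull--backs of $\Ss$ and $\Pp$ have simultaneous resolutions near this point, as smooth proper algebraic spaces \cite{Ar}. Extend $\Gamma$ by taking its closure. Specialization commutes with the composition of correspondences and with their action on $0$--cycles (\cite[20.3]{Fu}, \cite{Vi}). So unipotence passes from the very general fibre to the fibre over $b$.
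\end{proof}

\begin{corollary}
Let $S$ be as in Theorem \ref{main2}, with Picard number at least $h^{1,1}(S)-1$. Then the motive of $S$ is finite--dimensional.
\end{corollary}

\begin{proof}
The $K3$ surface $P$ has Picard number at least $19$, so its motive is finite--dimensional \cite{Pe}. The complement of $t_2(S)$ in the motive of $S$ is a sum of Tate motives.
\end{proof}

\section{Speculation}\label{spec}

\begin{remark}
Can Definition \ref{adm} be weakened to the hypothesis of Theorem \ref{vois}, so that the rational curves may meet arbitrary degenerations? Condition (b) enters the construction of the correspondence only through Lemma \ref{mono}. Without that lemma, a local monodromy could act on the limiting Weierstrass surface as a non--trivial automorphism. The $K3$ family would then acquire a multiple fibre, and the line bundle $L$ of Section \ref{seckey} need not descend to $T$. We have not been able to rule this out.
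\end{remark}

\begin{remark}
The lattice $k^\perp/\ZZ k$ attaches an elliptic $K3$ surface $P$ to {\em every\/} minimal surface $S$ of general type with $p_g=1$ and $q=0$. By Proposition \ref{ell}, Conjecture \ref{conj} for $S$ would follow from a correspondence mapping $A^2_{hom}(P)$ onto $A^2_{hom}(S)$. Our construction of such a correspondence needs $S$ to move, so it says nothing about rigid surfaces. Nor does it reach the very general projective $K3$ surface, whose transcendental lattice has rank $21$ and is too large for an elliptic partner.
\end{remark}

\end{document}
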